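\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rV}{\mathrm{V}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\wh}{\widehat}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
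\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title{Sheafiness of Flat-Adhesive Huber Pairs, and Its Converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Huber ring $A$ with a pair of definition $(A_0,I)$ is sheafy if every finitely presented $A_0$-algebra that is flat outside $\rV(I)$ has bounded $I$-power torsion. No noetherian, analytic or uniformity hypothesis is needed. For complete $A$, this condition is necessary and sufficient for strong sheafiness. It is also equivalent to local sheafiness of the analytic locus together with a GAGA isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

A Huber pair $(A,A^+)$ defines an adic space only when it is \emph{sheafy}, that is, when the structure presheaf $\cO_X$ on $X=\Spa(A,A^+)$ is a sheaf of topological rings. Huber \cite[Theorem 2.2]{H1} proved this for strongly noetherian Tate rings and for rings with a noetherian ring of definition. Kedlaya \cite[Theorem 1.2.11]{KedAr} proved it for strongly noetherian analytic rings. Zavyalov \cite[Theorem 1.1]{Z} generalized all three results: $\cO_X$ is an acyclic sheaf if $A$ is \emph{strongly rigid-noetherian}. This means that, for a pair of definition $(A_0,I)$, all the schemes $\Spec \wh{A_0}\langle T_1,\dots,T_n\rangle$ are noetherian outside $\rV(I)$. Gabber and Ramero treat a closely related class of rings in \cite[\S 15.5]{GR}. \smallskip

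This hypothesis still excludes some basic formal schemes. For example, it fails for $\cO_{\C_p}[[T]]$, the completion of the formal affine line at a closed point. So it is natural to ask what should replace it. The hypothesis is inherited by the rings $A\langle T_1,\dots,T_n\rangle$, so Zavyalov's theorem shows that all of them are sheafy. In the terminology of \cite{HK}, the pair is \emph{strongly sheafy}. The best possible replacement is therefore an algebraic condition that is equivalent to strong sheafiness. We give such a condition for arbitrary complete Huber rings. \smallskip

We call $(A_0,I)$ \emph{flat-adhesive} if every finitely presented $A_0$-algebra that is flat outside $\rV(I)$ has bounded $I$-power torsion.

\begin{thm}\label{thm:intro-1}(Theorem~\ref{thm:sheafy}) Suppose that a Huber pair $(A,A^+)$, not necessarily complete, has a flat-adhesive pair of definition. Then it is strongly sheafy, and $\rH^i(U,\cO_X)$ vanishes for all $i\geq 1$ and all rational subsets $U$ of $X=\Spa(A,A^+)$.
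\end{thm}

This contains Zavyalov's theorem (Lemma~\ref{lemma:noetherian}). Our second theorem gives the converse, and reduces the question to the analytic locus $X_a\subset X$. We say that $X_a$ is \emph{locally sheafy} if it is a union of sheafy rational subsets. We write $\cO_X^\sharp$ for the sheafification of $\cO_X$.

\begin{thm}\label{thm:intro-2}(Theorem~\ref{thm:converse}) Let $(A,A^+)$ be a complete Huber pair, and $(A_0,I)$ any pair of definition, with $I=(a_1,\dots,a_r)$. The following are equivalent.
\begin{enumerate}
\item $(A_0,I)$ is flat-adhesive.
\item $(A,A^+)$ is strongly sheafy.
\item $A\langle T\rangle$ is sheafy.
\item The $r$ Tate rings $A\langle \frac{a_1,\dots,a_r}{a_j}\rangle$ are sheafy, and a power of $I$ kills the cohomology of the cone of $A_0\to \RG(\Bl_I \Spec A_0,\cO)$.
\item $X_a$ is locally sheafy, and the natural map
\[
\rH^i\bigl(\Spec A\setminus \rV(IA),\cO\bigr)\to \rH^i\bigl(X_a,\cO_X^\sharp\bigr)
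\]
is bijective for every $i\geq 0$.
\end{enumerate}
If $A$ is analytic, these conditions are also equivalent to sheafiness of $(A,A^+)$.
\end{thm}

One might hope that the last sentence holds for all $A$. It does not: Example~\ref{exa:sharp} gives a sheafy $p$-adically complete ring $A$ such that $A\langle T\rangle$ is not sheafy. So the variable in (3) cannot be removed. We do not classify the sheafy rings that fail to be strongly sheafy.

\begin{cor}\label{cor:intro-val}(Lemma~\ref{lemma:valuation} and Theorem~\ref{thm:intro-1}) Let $R$ be a flat algebra of finite type over an arbitrary valuation ring, or a flat algebra topologically of finite type over a complete microbial valuation ring. Then the $I$-adic completion of $R$ is strongly sheafy for \emph{every} finitely generated ideal $I\subset R$.
\end{cor}

\begin{cor}(Corollary~\ref{cor:regular}) Let $A$ be a complete Huber ring with an ideal of definition generated by a regular sequence $a_1,\dots,a_r\in A_0$. Then $A$ is sheafy if and only if the $r$ Tate rings $A\langle \frac{a_1,\dots,a_r}{a_j}\rangle$ are sheafy.
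\end{cor}

The proof of Theorem~\ref{thm:intro-1} keeps the outline of Huber and Zavyalov. One undoes the completion in a \v{C}ech complex and compares the result with the cohomology of a projective $A_0$-scheme. The finiteness theorems that they use for this cohomology are not available to us. We replace them by noetherian approximation, in which the errors are Tor groups that the hypothesis bounds. To control the topology we use pro-vanishing of Koszul homology, known as weak proregularity (see \cite{Sch}). \smallskip

The converse needs two more ideas. First, the flattening theorem of Raynaud and Gruson \cite{RG} shows that flat-adhesiveness can be tested on the cohomology of blow-ups of $\Spec A_0$ itself (Theorem~\ref{thm:blow-up}). The use of flattening in rigid geometry goes back to Raynaud and to Bosch and L\"utkebohmert \cite{BL}. Second, the charts of such a blow-up cover only $X_a$, so sheafiness of $X$ does not control its cohomology. We recover this cohomology from the subsets $|I|\leq|T|\neq 0$ and $|I|\leq |T^2|\neq 0$ of the disc over $X$, which have the same non-analytic points (Lemma~\ref{lemma:one-variable}). \smallskip

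Another line of work proves sheafiness from uniformity. Buzzard and Verberkmoes \cite{BV} and Mihara \cite{M} treated stably uniform Tate rings, and Hansen and Kedlaya \cite{HK} studied subclasses with good permanence properties. In the non-analytic case, Liu \cite{L} extended the method to stably uniform Banach rings and proved that $\mathbf A_{\mathrm{inf}}(R^+)$ is sheafy. The rings in Corollary~\ref{cor:intro-val} are in general neither rigid-noetherian nor stably uniform (Remark~\ref{rmk:new}). For Tate $R$, we recover the sheafiness of $\mathbf A_{\mathrm{inf}}(R^+)$ and extend it to all flat finitely presented algebras over that ring (Example~\ref{exa:Ainf}).

\section{Flat-Adhesive Pairs and Rational Localizations}

We introduce our hypothesis, give examples, and fix notation for \v{C}ech complexes. Rings are commutative, and complete groups are Hausdorff.

\begin{defn} A \emph{pair} $(R,I)$ is a ring with a finitely generated ideal. An $R$-module $M$ is \emph{torsion} if $M=M[I^\infty]$, and \emph{negligible} if $I^nM=0$ for some $n$. It has \emph{bounded torsion} if $M[I^\infty]$ is negligible. A morphism of complexes is a \emph{weak isomorphism} if each cohomology module of its cone is negligible.
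\end{defn}

Torsion modules and negligible modules both form Serre subcategories. In particular, weak isomorphisms are stable under composition.

\begin{defn}\label{defn:flat-adhesive} Let $(R,I)$ be a pair. An $R$-algebra $C$ is \emph{rigid-flat} if it is of finite type and $C[1/a]$ is flat and finitely presented over $R[1/a]$ for every $a\in I$. The pair is \emph{flat-adhesive} if every rigid-flat $R$-algebra has bounded torsion.
\end{defn}

The first part of the next lemma shows that this agrees with the definition in the introduction.

\begin{lemma}\label{lemma:permanence} Let $(R,I)$ be a pair.
\begin{enumerate}
\item In Definition~\ref{defn:flat-adhesive} it suffices to test finitely presented rigid-flat algebras.
\item If $(R,I)$ is flat-adhesive and $C$ is rigid-flat over $R$, then $(C,IC)$ is flat-adhesive.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C=R[S_1,\dots,S_n]/\mathfrak c$ be rigid-flat. Choose a finitely generated ideal $\mathfrak c'\subset\mathfrak c$ that agrees with $\mathfrak c$ after inverting any one of finitely many generators of $I$. Then $C'=R[S_1,\dots,S_n]/\mathfrak c'$ is rigid-flat, and $C'\to C$ has torsion kernel. So $C'[I^\infty]\to C[I^\infty]$ is surjective, which proves (1). Part (2) holds because a rigid-flat $C$-algebra is rigid-flat over $R$.
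\end{proof}

\begin{lemma}\label{lemma:noetherian} A complete strongly rigid-noetherian Huber ring has a flat-adhesive pair of definition.
\end{lemma}
\begin{proof}
Let $A_0$ be $I$-adically complete, with every $A_0\langle T_1,\dots,T_n\rangle$ noetherian outside $\rV(I)$. By the theorem of Fujiwara, Gabber and Kato \cite[Theorem 0.8.4.8]{FK}, every finite module over $A_0[S_1,\dots,S_n]$ has bounded torsion. This applies to every $A_0$-algebra of finite type.
\end{proof}

\begin{lemma}\label{lemma:valuation} Let $V$ be a valuation ring and $R$ a flat $V$-algebra. Assume that $R$ is of finite type, or that $V$ is complete microbial and $R$ is topologically of finite type. Then $(R,I)$ is flat-adhesive for every ideal $I=(a_1,\dots,a_r)$.
\end{lemma}
\begin{proof}
Let $C$ be rigid-flat. The ring $\overline C=C/C[I^\infty]$ embeds in $\prod_j C[1/a_j]$, so it is torsion-free over $V$.

In the first case, $\overline C$ is flat and of finite type over a domain, hence finitely presented over $V$ \cite[I, Corollaire 3.4.7]{RG}. In the second case, $V$ is topologically universally adhesive by a theorem of Gabber \cite[\S 0.9.2]{FK}. This implies that a finite $R[S_1,\dots,S_n]$-module that is torsion-free over $V$ is finitely presented. So $\overline C$ is finitely presented over $R$.

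In both cases the ideal $C[I^\infty]$ is finitely generated, and therefore negligible.
\end{proof}

\begin{rmk}\label{rmk:new} Lemma~\ref{lemma:valuation} applies to $R=\cO_{\C_p}[x,y]/(xy^2)$ and $I=(p,x,y)$. The ring $\wh R[1/x]$ is not noetherian: in its quotient $(\cO_{\C_p}/p)((x))$ the ideals $(p^{1/n})$ increase strictly. The same argument applies to $\cO_{\C_p}[[x]]$. The ring $\wh R$ is not stably uniform either, since the non-reduced Tate ring $\C_p\langle x/p,y/p\rangle/(xy^2)$ is one of its rational localizations.
\end{rmk}

Now let $(A,A^+)$ be a Huber pair with a pair of definition $(A_0,I)$, and let $X=\Spa(A,A^+)$. Since $A_0$ is open and the elements of $I$ are topologically nilpotent,
\begin{equation}\label{eq:invert}
A_0[1/a]=A[1/a]\qquad\text{for all } a\in I.
\end{equation}
We always equip $A\langle T_1,\dots,T_n\rangle$ with the smallest ring of integral elements containing $A^+$ and the $T_i$. The following facts about rational localizations are from \cite[\S 1]{H1}; see also \cite[\S 2]{Z}.

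\begin{setup}\label{setup} Let $\cU=\{U_j=X(F_j/s_j)\}$ be a finite ordered family of rational subsets, \emph{not necessarily covering} $X$. Here $s_j\in A$, and $F_j\subset A$ is a finite set generating an open ideal. For a set $\sigma$ of indices, put
\[
U_\sigma=\bigcap_{j\in\sigma}U_j,\qquad A_\sigma=A[1/s_j: j\in\sigma],\qquad A_{0,\sigma}=A_0[f/s_j: j\in\sigma,\ f\in F_j]\subset A_\sigma .
\]
For $\sigma=\emptyset$ these are $X$, $A$ and $A_0$. The ring $A_\sigma$ is a Huber ring with pair of definition $(A_{0,\sigma},IA_{0,\sigma})$, and its completion is $\cO_X(U_\sigma)$. Moreover $U_\sigma=\Spa(A_\sigma,A_\sigma^+)$ for a suitable $A_\sigma^+$, compatibly with rational subsets and structure presheaves.

We form the augmented alternating \v{C}ech complexes $K(\cU)\subset C(\cU)$, with
\[
K^i(\cU)=\prod_{|\sigma|=i+1}A_{0,\sigma},\qquad C^i(\cU)=\prod_{|\sigma|=i+1}A_\sigma\qquad (i\geq -1),
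\]
and their termwise completions $\wh K(\cU)\subset\wh C(\cU)$. Thus $\wh C(\cU)$ is the augmented \v{C}ech complex of $\cO_X$, and the subcomplexes $I^n\wh K(\cU)$ form a basis of neighborhoods of $0$ in it.
\end{setup}

\begin{lemma}\label{lemma:rational} If $(A_0,I)$ is flat-adhesive, then so is each $(A_{0,\sigma},IA_{0,\sigma})$.
\end{lemma}
\begin{proof}
Applying \eqref{eq:invert} to $A$ and to $A_\sigma$, we get $A_{0,\sigma}[1/a]=A_0[1/a][1/s_j:j\in\sigma]$ for $a\in I$. So $A_{0,\sigma}$ is rigid-flat over $A_0$, and Lemma~\ref{lemma:permanence} applies.
\end{proof}

\section{Sheafiness of Flat-Adhesive Huber Pairs}

In this section we prove Theorem~\ref{thm:intro-1}. The algebraic input is Theorem~\ref{thm:strict}, which is proved in Appendix~\ref{appendix}. We begin with two lemmas that hold for all Huber pairs.

\begin{defn} A finite set $F\subset A$ that generates the unit ideal defines the \emph{standard covering} $\{X(F/f)\}_{f\in F}$ of $X$. A \emph{binary covering} of a rational subset $U$ is a standard covering defined by two elements of $\cO_X(U)$.

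A complex of topological groups is \emph{strictly exact} if each differential is a continuous open surjection onto the kernel of the next one.
\end{defn}

All our topological groups have a countable basis of open subgroups at $0$. For such groups, completion preserves strict exactness \cite[III.2.12, Lemma 2]{Bou}. In particular it preserves open surjections.

\begin{lemma}\label{lemma:refine} Let $(A,A^+)$ be a Huber pair, not necessarily complete. Every open covering of $X$ is refined by
\begin{enumerate}
\item a standard covering;
\item a covering obtained from $\{X\}$ in finitely many steps, each of which replaces one member by a binary covering of it.
\end{enumerate}
\end{lemma}
\begin{proof}
For complete rings, (1) is \cite[Lemma 2.6]{H1}. So there is a refinement defined by a set $G=\{g_0,\dots,g_n\}\subset\wh A$ with $\sum b_jg_j=1$ for some $b_j\in\wh A$. Choose $N$ such that $b_jI^N\wh{A_0}\subset I\wh{A_0}$ for all $j$. For $\epsilon\in I^N\wh{A_0}$ and $x\in X$, the identity $\epsilon=\sum(\epsilon b_j)g_j$ gives $|\epsilon(x)|<\max_j|g_j(x)|$.

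Choose $f_j\in A$ with $f_j-g_j\in I^N\wh{A_0}$, and let $F$ consist of the $f_j$ and finitely many generators of $I^N$. Then $X(F/f_j)=X(G/g_j)$, and $X(F/f)$ is empty for the remaining $f\in F$. The ideal $FA$ is open, so $A\to A/FA$ extends to $\wh A$. Since $F\wh A$ contains $G$, we get $A/FA=0$. This proves (1). \smallskip

For (2), start from a standard covering defined by $f_0,\dots,f_n$, and write $1=\sum h_j$ with $h_j\in f_jA$. On each member of the binary covering defined by $h_0$ and $h_1+\dots+h_n$, one of these two elements is a unit. Repeating this, we reduce to the case where some $f_j$ is a unit. Then $f_j$ and any $f_k$ define a binary covering. On each member, one of the two is a unit that dominates the other. We keep that one and compare it with the next element. In the end, each piece lies in a member of the standard covering.
\end{proof}

The reduction to binary coverings is due to Tate, Kedlaya--Liu and Gabber--Ramero; see \cite[\S 2.4]{KL} and \cite[\S 1.6]{KedAr}. Liu \cite{L} observed that it does not require analyticity. The next lemma is the usual application of this reduction. We use null sequences in place of the open mapping theorem.

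\begin{lemma}\label{lemma:criterion} The following are equivalent for a Huber pair $(A,A^+)$.
\begin{enumerate}
\item It is sheafy.
\item Every finite rational covering of a rational subset has strictly exact augmented \v{C}ech complex.
\item Every open covering of a rational subset is refined by a finite rational covering with strictly exact augmented \v{C}ech complex.
\end{enumerate}
They imply that $\rH^i(U,\cO_X)=0$ for $i\geq1$ and rational $U$.
\end{lemma}
\begin{proof}
For rational $U$, let $\cN(U)$ be the group of sequences in $\cO_X(U)$ that tend to $0$. The presheaf $\cO_X$ is a direct summand of $\cN$. By first countability, a continuous surjection is open if and only if null sequences lift to null sequences. Likewise, a continuous injection is an embedding if and only if every sequence with null image is null. Hence a \v{C}ech complex of $\cO_X$ is strictly exact if and only if that of $\cN$ is exact. Since rational subsets form a basis of quasi-compact opens stable under intersections, (1) holds if and only if $\cN$ is a sheaf on this basis. \smallskip

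Clearly (2) implies (3). A presheaf is a sheaf if every covering of every object has a refinement for which the sheaf axiom holds. So (3) implies (1). \smallskip

Assume (1). Let $U=U_1\cup U_2$ be a binary covering, defined by $f,g\in B=\cO_X(U)$, and let $(B_0,IB_0)$ be a pair of definition of $B$. The difference map $B[1/f]\oplus B[1/g]\to B[1/fg]$ is surjective. It maps $I^nB_0[g/f]\oplus I^nB_0[f/g]$ onto $I^nB_0[g/f,f/g]$, so it is open. Its completion is then an open surjection, and hence
\[
\cN(U_1)\oplus\cN(U_2)\to\cN(U_1\cap U_2)
\]
is surjective.

We now show by induction on $i\geq 1$ that $\rH^i(U,\cN)=0$ for all rational $U$. By the Mayer--Vietoris sequence, $\rH^i(U,\cN)\to\rH^i(U_1,\cN)\oplus\rH^i(U_2,\cN)$ is injective for every binary covering. This uses the surjectivity above if $i=1$, and the induction hypothesis if $i>1$. Every cohomology class vanishes locally, so it vanishes by Lemma~\ref{lemma:refine}(2). This gives the last assertion, and Leray's theorem on acyclic coverings gives (2).
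\end{proof}

\begin{thm}\label{thm:sheafy} Suppose that a Huber pair $(A,A^+)$ has a flat-adhesive pair of definition $(A_0,I)$. Then it is strongly sheafy, and $\rH^i(U,\cO_X)$ vanishes for all $i\geq 1$ and all rational $U\subset X$.
\end{thm}
\begin{proof}
{\it Step 1. Reduction to a standard covering of $X$}: The ring $A[T_1,\dots,T_n]$ has the ring of definition $A_0[T_1,\dots,T_n]$, which is flat-adhesive by Lemma~\ref{lemma:permanence}. So it is enough to verify Lemma~\ref{lemma:criterion}(3). By Lemma~\ref{lemma:rational}, every rational subset is the spectrum of a Huber pair satisfying our hypothesis. By Lemma~\ref{lemma:refine}(1), it remains to prove that $\wh C(\cU)$ is strictly exact when $\cU$ is the standard covering defined by $f_0,\dots,f_n\in A$. It suffices to prove the same for $C(\cU)$. \smallskip

{\it Step 2. $C(\cU)$ is exact}: It is the augmented \v{C}ech complex of the covering of $\Spec A$ by the open sets $\mathrm D(f_j)$. \smallskip

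{\it Step 3. The differentials of $C(\cU)$ are open onto their images}: Let $Y\subset\PP^n_{A_0}$ be the scheme-theoretic image of the affine morphism
\[
(f_0:\dots:f_n)\colon\Spec A\to\PP^n_{A_0}.
\]
By \eqref{eq:invert}, over the complement of $\rV(I)$ this morphism is a section of the projective space. So $Y\to\Spec A_0$ is an isomorphism outside $\rV(I)$. The standard affine charts of $Y$ and their intersections have coordinate rings $A_{0,\sigma}$. Thus the augmented \v{C}ech complex of $Y$ is $K(\cU)$.

By Theorem~\ref{thm:strict}, for every $k$ there is an $m$ such that each cocycle in $I^mK(\cU)$ is the coboundary of an element of $I^kK(\cU)$. These subcomplexes form a basis of neighborhoods of $0$ in $C(\cU)$, so this is the required openness.
\end{proof}

\section{Characterization of Strongly Sheafy Huber Pairs}

In this section $(A,A^+)$ is a \emph{complete} Huber pair with a pair of definition $(A_0,I)$. For an ideal of definition $J=(g_1,\dots,g_r)$ of $A_0$, we put
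\[
\cV_J=\{V_1,\dots,V_r\},\qquad V_j=X\Bigl(\frac{g_1,\dots,g_r}{g_j}\Bigr).
\]
This family covers $X_a$, and $g_j$ is a topologically nilpotent unit in $\cO_X(V_j)$. By \eqref{eq:invert}, $K(\cV_J)$ is the augmented \v{C}ech complex of the standard affine covering of $\Bl_J\Spec A_0$. Its cohomology is torsion, because the blow-up is an isomorphism outside $\rV(J)$. \smallskip

We use two facts about derived $I$-complete modules.
\begin{itemize}
\item They are closed under kernels, cokernels and extensions. They include all $I$-adically complete modules, and hence all negligible ones. No element of $I$ acts bijectively on a non-zero one. See \cite[Tag 091N]{Stacks}.
\item A derived $I$-complete torsion module is negligible. This is the main theorem of \cite{Bh}.
\end{itemize}

Given $g_1,\dots,g_r$ as above, call a complex $Q$ of $A_0$-modules \emph{local} if $\Kos(g_1,\dots,g_r)\otimes Q$ is acyclic, where $\Kos$ denotes the Koszul complex. This holds if some $g_j$ acts bijectively on the cohomology of $Q$. Local complexes are stable under cones.

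\begin{lemma}\label{lemma:local} A local complex $Q$ is acyclic if its cohomology is torsion, or if its cohomology is derived $I$-complete.
\end{lemma}
\begin{proof}
The cohomology of $Q_j=\Kos(g_1,\dots,g_j)\otimes Q$ is again torsion, respectively derived complete. If $Q_j$ is acyclic, then $g_j$ acts bijectively on the cohomology of $Q_{j-1}$, which must therefore vanish. We conclude by descending induction on $j$.
\end{proof}

\begin{lemma}\label{lemma:compare} Let $\cU$ be a family as in Set-up~\ref{setup}.
\begin{enumerate}
\item $\wh C(\cU)$ has torsion cohomology if and only if $\wh K(\cU)$ has negligible cohomology.
\item For $\cU=\cV_J$, this happens if and only if $A_0\to\RG(\Bl_J\Spec A_0,\cO)$ is a weak isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
The terms of $\wh C(\cU)/\wh K(\cU)$ are torsion, and the cohomology of $\wh K(\cU)$ is derived complete. So (1) follows from \cite{Bh}. \smallskip

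For (2), let $Q$ be the cone of $K(\cV_J)\to\wh K(\cV_J)$. This map is the identity in degree $-1$. If $j\in\sigma$, then $JA_{0,\sigma}$ is generated by the non-zero-divisor $g_j$. So $g_j$ is a non-zero-divisor in $\wh{A_{0,\sigma}}$, and $A_{0,\sigma}\to\wh{A_{0,\sigma}}$ is an isomorphism modulo $g_j$. Hence the cone of this last map is local, and so is $Q$.

If $\wh K(\cV_J)$ has negligible cohomology, then $Q$ has torsion cohomology. If $K(\cV_J)$ has negligible cohomology, then $Q$ has derived complete cohomology. In either case $Q$ is acyclic by Lemma~\ref{lemma:local}, so the other complex has negligible cohomology too.
\end{proof}

\begin{lemma}\label{lemma:one-variable} If $A\langle T\rangle$ is sheafy, then $\wh K(\cV_J)$ has negligible cohomology for every ideal of definition $J=(g_1,\dots,g_r)$.
\end{lemma}
\begin{proof}
Write $\wh K=\wh K(\cV_J)$ and $\wh C=\wh C(\cV_J)$. \smallskip

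{\it Step 1. A covering in the disc}: Let $X'$ be the adic spectrum of $A\langle T\rangle$, and $V'_j\subset X'$ the preimage of $V_j$. For $e=1,2$ put
\[
U_e=X'\Bigl(\frac{g_1,\dots,g_r}{T^e}\Bigr).
\]
Since $|T|\leq 1$ on $X'$, we have $U_2\subset U_1$. If a point of $U_1$ lies in no $V'_j$, then all the $g_j$ vanish there, so it lies in $U_2$. Thus
\[
\{U_2,\ U_1\cap V'_1,\ \dots,\ U_1\cap V'_r\}
\]
is a covering of $U_1$. Its augmented \v{C}ech complex $D$ is strictly exact by Lemma~\ref{lemma:criterion}.

Let $D_e$ be the augmented \v{C}ech complex of the family $\{U_e\cap V'_j\}_j$ in $U_e$, and $\rho\colon D_1\to D_2$ the restriction. Sorting the terms of $D$ according to whether they involve $U_2$, we find
\[
D^i=D_1^i\oplus D_2^{i-1},\qquad d(u,y)=(du,\ \rho(u)-dy).
\]

{\it Step 2. Coefficients of Laurent series}: The ring $\cO_{X'}(U_e\cap V'_\sigma)$ is the completion of $\cO_X(V_\sigma)[T^{\pm1}]$ for the $J$-adic topology on the ring of definition
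\[
\wh{A_{0,\sigma}}\Bigl[T,\frac{g_1}{T^e},\dots,\frac{g_r}{T^e}\Bigr]=\bigoplus_{k\in\Z}J^{w_e(k)}\wh{A_{0,\sigma}}\cdot T^{-k},\qquad w_e(k)=\max(0,\lceil k/e\rceil).
\]
This includes the case $\sigma=\emptyset$. So a basis of neighborhoods of $0$ in $D_e$ is given by the closures $D_{e,n}$ of the subcomplexes $\bigoplus_kJ^{n+w_e(k)}\wh K\cdot T^{-k}$, for $n\geq 0$. Taking the coefficient of $T^{-k}$ extends by continuity to maps of complexes $\pi_k\colon D_e\to\wh C$. They satisfy
\[
\pi_k\circ\rho=\pi_k,\qquad \pi_k(D_{e,n})\subset J^{n+w_e(k)}\wh K.
\]

{\it Step 3. Successive approximation}: By strict exactness, there is a $c\geq 0$ such that every cocycle of $D$ in $D_{1,c}\oplus D_{2,c}$ is the coboundary of an element of $D_{1,0}\oplus D_{2,0}$.

Let $k>c$, and let $z\in J^{c+k}\wh K^i$ be a cocycle. Since $w_2(2k)=k$, we have $zT^{-2k}\in D_{2,c}$, and $(0,zT^{-2k})$ is a cocycle of $D$. Therefore
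\[
zT^{-2k}=\rho(u)+dy\qquad\text{with } u\in D^i_{1,0},\quad du=0,\quad y\in D^{i-1}_{2,0}.
\]
Applying $\pi_{2k}$, we get $z=z'+dy_k$, where $y_k\in J^k\wh K^{i-1}$ and $z'\in J^{2k}\wh K^i$ is a cocycle. As $2k\geq c+(k+1)$, we can repeat the argument with $z'$ and $k+1$.

Start with $k=c+1$. Since $\wh K$ is complete, every cocycle in $J^{2c+1}\wh K$ is the coboundary of a convergent sum $\sum_{k>c}y_k$. So $J^{2c+1}$ kills the cohomology of $\wh K$.
\end{proof}

\begin{thm}\label{thm:converse} Conditions (1)--(5) of Theorem~\ref{thm:intro-2} are equivalent. If $A$ is analytic, they are equivalent to sheafiness of $(A,A^+)$.
\end{thm}
\begin{proof}
{\it Step 1. Equivalence of (1), (2) and (3)}: Theorem~\ref{thm:sheafy} shows that (1) implies (2), and (2) trivially implies (3). Assume (3). Any finitely generated ideal $J\subset A_0$ with $\rV(J)=\rV(I)$ is an ideal of definition. By Lemmas~\ref{lemma:one-variable} and~\ref{lemma:compare}, $A_0\to\RG(\Bl_J\Spec A_0,\cO)$ is a weak isomorphism for all such $J$. So Theorem~\ref{thm:blow-up} gives (1). \smallskip

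{\it Step 2. The analytic case}: Suppose that $X=X_a$ is sheafy. Then each $\cV_J$ covers $X$, so $\wh C(\cV_J)$ is exact by Lemma~\ref{lemma:criterion}. Again Lemma~\ref{lemma:compare} and Theorem~\ref{thm:blow-up} give (1). \smallskip

{\it Step 3. A reformulation of (5)}: Suppose that $X_a$ is locally sheafy. It is quasi-compact, so it has a finite covering $\cW$ by sheafy rational subsets, each contained in a member of $\cV_I$. We claim that, for any such $\cW$, the maps in (5) are bijective if and only if $\wh C(\cW)$ has torsion cohomology.

Put $S=\Spec A\setminus\rV(IA)$. The support map $(X_a,\cO_X^\sharp)\to S$ is a morphism of ringed spaces, and it gives $A$-linear maps
\[
A\xrightarrow{\ \alpha\ }\RG(S,\cO)\xrightarrow{\ \beta\ }\RG(X_a,\cO_X^\sharp).
\]
By Lemma~\ref{lemma:criterion}, the last complex is computed by the \v{C}ech complex of $\cW$. So the cone of $\beta\alpha$ is $\wh C(\cW)$. The cone of $\alpha$ has torsion cohomology. Hence $\wh C(\cW)$ has torsion cohomology if and only if the cone of $\beta$ does.

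The source and the target of $\beta$ are represented by finite \v{C}ech complexes, in each factor of which some $a_j$ is invertible. So the cone of $\beta$ is local. By Lemma~\ref{lemma:local}, it has torsion cohomology if and only if it is acyclic. This proves the claim. \smallskip

{\it Step 4. Equivalence of (1), (4) and (5)}: Theorems~\ref{thm:sheafy} and~\ref{thm:blow-up} show that (1) implies (4). If (4) holds, we can take $\cW=\cV_I$ in Step~3, and Lemma~\ref{lemma:compare} gives (5).

Assume (5). By Step~3 and Lemma~\ref{lemma:compare}(1), the complex $\wh K(\cW)$ has negligible cohomology. Its term in degree $-1$ is $A_0$. Its other terms are finite products of rings of definition of the complete sheafy Tate rings $\cO_X(W_\sigma)$, $\sigma\neq\emptyset$. These rings of definition are flat-adhesive by Step~2. So Corollary~\ref{cor:descent} gives (1).
\end{proof}

\begin{rmk} Condition (1) does not involve $A^+$, and condition (2) does not involve $(A_0,I)$. So all five conditions depend only on the complete topological ring $A$.
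\end{rmk}

\begin{cor}\label{cor:regular} Suppose that $I$ is generated by a regular sequence $a_1,\dots,a_r\in A_0$. Then $A$ is sheafy if and only if the Tate rings $A\langle\frac{a_1,\dots,a_r}{a_j}\rangle$ are sheafy. In that case $(A_0,I)$ is flat-adhesive.
\end{cor}
\begin{proof}
Rational localizations of a sheafy pair are sheafy. Conversely, $A_0\to\RG(\Bl_I\Spec A_0,\cO)$ is an isomorphism for a regular sequence \cite[VII, Lemme 3.5]{SGA6}. So sheafiness of the $r$ Tate rings gives condition (4).
\end{proof}

\begin{exa}\label{exa:Ainf} Let $(R,R^+)$ be a perfectoid Tate pair of characteristic $p$ with pseudo-uniformizer $\varpi$. The sequence $p,[\varpi]$ is regular in $\mathbf A_{\mathrm{inf}}(R^+)=W(R^+)$, and the two associated Tate rings are sheafy by \cite[Proposition 3.6]{KedAinf}. So $(W(R^+),(p,[\varpi]))$ is flat-adhesive. By Lemma~\ref{lemma:permanence} and Theorem~\ref{thm:sheafy}, the $(p,[\varpi])$-adic completion of any flat finitely presented $W(R^+)$-algebra is strongly sheafy. Sheafiness of $W(R^+)$ itself is due to Liu \cite[Theorem 1.1]{L}.
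\end{exa}

For adic rings, strong sheafiness is a local property of the formal scheme.

\begin{cor} Suppose that $A=A_0$, and let $f_1,\dots,f_n\in A$ generate the unit ideal. Then $A$ is strongly sheafy if and only if each $I$-adic completion $A[1/f_j]^\wedge$ is.
\end{cor}
\begin{proof}
If $A$ is strongly sheafy, then it is flat-adhesive. So is $A[1/f_j]$, and Theorem~\ref{thm:sheafy} applies.

Conversely, assume that the $A[1/f_j]^\wedge$ are strongly sheafy. By the first part, so are the rings $A[1/f_j:j\in\sigma]^\wedge$ for $\sigma\neq\emptyset$, and hence they are flat-adhesive. The augmented \v{C}ech complex of this covering of $\Spf A$ is exact, because it is the limit of a tower of exact complexes with surjective transition maps. Now apply Corollary~\ref{cor:descent} and Theorem~\ref{thm:sheafy}.
\end{proof}

\begin{exa}\label{exa:sharp} Let $M$ be the $p$-adic completion of $\bigoplus_{n\geq1}\Z/p^n$. Let $A=\Z_p\oplus M$, with $M^2=0$ and the $p$-adic topology. The space $\Spa(A,A)=\Spa(\Z_p,\Z_p)$ has two points, exactly one of which is open. So every covering of a non-empty open set contains that set, and $A$ is sheafy. But $A$ has unbounded $p$-power torsion. By Theorem~\ref{thm:converse}, $A\langle T\rangle$ is not sheafy.

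We have $M=M[p^\infty]+p^nM$ for all $n$. So the image of $M$ in $M[1/p]$ is $p$-divisible, and it dies in the completed rational localization at $p$. Hence the analytic locus of the non-sheafy ring $A\langle T\rangle$ is the closed unit disc over $\Q_p$. Thus the cohomological conditions in (4) and (5) cannot be dropped, even when the analytic locus is a smooth rigid space.
\end{exa}

\appendix

\section{Cohomology of Blow-Ups}\label{appendix}

This appendix is purely algebraic, and uses nothing from the paper after Lemma~\ref{lemma:permanence}. We fix a pair $(R,I)$ with $I=(a_1,\dots,a_r)$. \smallskip

The ring $R$ is the filtered union of its finitely generated subrings $\Lambda$ that contain the $a_j$. For such $\Lambda$ we put $\fa=(a_1,\dots,a_r)\Lambda$. By \cite[8.8.2 and 11.2.6]{EGA}, every finitely presented rigid-flat $R$-algebra has the form $E\otimes_\Lambda R$, with $E$ rigid-flat over some $(\Lambda,\fa)$. An $R$-module is negligible for $I$ if and only if it is negligible for $\fa$.

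We also note that a weak isomorphism of bounded above complexes remains a weak isomorphism after derived tensor product with a module. Indeed, the Tor spectral sequence of the cone has finitely many terms in each total degree, and they are all negligible.

\begin{defn} Let $(\Lambda,\fa)$ be a pair with $\Lambda$ noetherian, and $E$ a rigid-flat $\Lambda$-algebra. A $\Lambda$-module $M$ is \emph{transversal to $E$} if $E\otimes_\Lambda M$ has bounded torsion and $\Tor_i^\Lambda(E,M)$ is negligible for every $i>0$.
\end{defn}

\begin{lemma}\label{lemma:tor} Let $\Lambda$, $\fa$, $E$ be as above, and let $B$ be a $\Lambda$-algebra such that $(B,\fa B)$ is flat-adhesive. Then $B$ is transversal to $E$.
\end{lemma}
\begin{proof}
The $B$-algebra $E\otimes_\Lambda B$ is rigid-flat, so it has bounded torsion. Write $E$ as a quotient of $P=\Lambda[S_1,\dots,S_n]$. Put $Z_0=E$ and choose exact sequences
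\[
0\to Z_i\to F_{i-1}\to Z_{i-1}\to0\qquad(i\geq1)
\]
with $F_{i-1}$ finite free over $P$. By induction on $i$, the finite $P$-module $Z_i$ is flat over $\Lambda$ outside $\rV(\fa)$. So the trivial square-zero extension $(P\oplus Z_i)\otimes_\Lambda B$ is a rigid-flat $B$-algebra, and hence $Z_i\otimes_\Lambda B$ has bounded torsion. Now
\[
\Tor_i^\Lambda(E,B)\simeq\Tor_1^\Lambda(Z_{i-1},B)\subset Z_i\otimes_\Lambda B
\]
is a torsion submodule, so it is negligible.
\end{proof}

\begin{lemma}\label{lemma:descent} Let $\Lambda$, $\fa$, $E$ be as above. Let $M\to N^\bullet=(N^0\to\dots\to N^d)$ be a weak isomorphism, where $M$ is a $\Lambda$-module and each $N^j$ is transversal to $E$. Then $E\otimes_\Lambda M$ has bounded torsion.
\end{lemma}
\begin{proof}
Let $\overline N{}^j$ be the quotient of $E\otimes_\Lambda N^j$ by its torsion. By transversality, each $E\Lotimes_\Lambda N^j\to\overline N{}^j$ is a weak isomorphism. Since $N^\bullet$ is finite, both maps in
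\[
E\Lotimes_\Lambda M\to E\Lotimes_\Lambda N^\bullet\to\overline N{}^\bullet
\]
are weak isomorphisms. Taking $\rH^0$, we see that $E\otimes_\Lambda M\to\overline N{}^0$ has negligible kernel. This kernel contains all the torsion, because $\overline N{}^0$ has none.
\end{proof}

\begin{cor}\label{cor:descent} Let $R\to(N^0\to\dots\to N^d)$ be a weak isomorphism of complexes of $R$-modules. Suppose that each $N^j$ is a finite product of $R$-algebras $B$ with $(B,IB)$ flat-adhesive. Then $(R,I)$ is flat-adhesive.
\end{cor}
\begin{proof}
By Lemma~\ref{lemma:permanence}(1), it suffices to bound the torsion of the algebras $E\otimes_\Lambda R$. This is done by Lemmas~\ref{lemma:tor} and~\ref{lemma:descent}.
\end{proof}

For a closed subscheme $Y\subset\PP^n_R$ and a non-empty $\sigma\subset\{0,\dots,n\}$, let $R_\sigma$ be the coordinate ring of $Y\cap\mathrm D_+(\prod_{j\in\sigma}x_j)$. These rings form the alternating \v{C}ech complex $R_\bullet$, which computes $\RG(Y,\cO_Y)$.

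\begin{thm}\label{thm:blow-up} The following are equivalent.
\begin{enumerate}
\item $(R,I)$ is flat-adhesive.
\item $R\to\RG(Y,\cO_Y)$ is a weak isomorphism for every closed subscheme $Y\subset\PP^n_R$ such that $Y\to\Spec R$ is an isomorphism outside $\rV(I)$.
\item $R\to\RG(\Bl_J\Spec R,\cO)$ is a weak isomorphism for every finitely generated ideal $J$ with $\rV(J)=\rV(I)$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (2) implies (3). \smallskip

{\it Step 1. (1) implies (2)}: The complement of $\rV(I)$ is quasi-compact, and $Y$ is finitely presented over it. So finitely many of the equations of $Y$ define a closed subscheme $Y'\supset Y$ that agrees with $Y$ outside $\rV(I)$. By \cite[8.10.5]{EGA}, for large $\Lambda$ we have $Y'=Z\times_\Lambda R$, where $Z\subset\PP^n_\Lambda$ is closed and $Z\to\Spec\Lambda$ is an isomorphism outside $\rV(\fa)$.

Let $E_\sigma$ be the coordinate rings of the charts of $Z$. They are rigid-flat over $\Lambda$. The cohomology of the cone of $\Lambda\to E_\bullet$ is torsion, and it is finitely generated by Serre's finiteness theorem. So $\Lambda\to E_\bullet$ is a weak isomorphism, and hence so is $R\to E_\bullet\Lotimes_\Lambda R$.

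Each $E_\sigma\otimes_\Lambda R\to R_\sigma$ is surjective with torsion kernel. By Lemma~\ref{lemma:tor}, each $E_\sigma\Lotimes_\Lambda R\to R_\sigma$ is therefore a weak isomorphism. So the composite $R\to E_\bullet\Lotimes_\Lambda R\to R_\bullet$ is a weak isomorphism. \smallskip

{\it Step 2. (3) implies (1)}: We must bound the torsion of $E\otimes_\Lambda R$, with $E$ rigid-flat over $\Lambda$. The flattening theorem \cite[I, Th\'eor\`eme 5.2.2]{RG} gives an ideal $\fb'\subset\Lambda$ with $\rV(\fb')\subset\rV(\fa)$ such that the strict transform of $\Spec E$ is flat over $\Bl_{\fb'}\Spec\Lambda$. Put $\fb=\fa\fb'$, so that $\rV(\fb)=\rV(\fa)$. Pull the strict transform back to $Z=\Bl_\fb\Spec\Lambda$. We get a closed subscheme of $Z\times_\Lambda E$ that is flat over $Z$ and equals $Z\times_\Lambda E$ outside $\rV(\fa)$.

Choose generators $b_0,\dots,b_n$ of $\fb$. Let $\Lambda_\sigma$ and $R_\sigma$ be the coordinate rings of the corresponding charts of $Z$ and of $Y=\Bl_{\fb R}\Spec R$. Then $R_\sigma$ is a $\Lambda_\sigma$-algebra. Over $\Spec\Lambda_\sigma$, our closed subscheme is given by a surjection $E\otimes_\Lambda\Lambda_\sigma\to E'_\sigma$ with torsion kernel, where $E'_\sigma$ is flat over $\Lambda_\sigma$.

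The ring $\Lambda_\sigma$ is noetherian, hence flat-adhesive. By Lemma~\ref{lemma:tor}, $E\Lotimes_\Lambda\Lambda_\sigma\to E'_\sigma$ is a weak isomorphism. Applying $-\Lotimes_{\Lambda_\sigma}R_\sigma$ and using flatness, we get a weak isomorphism
\[
E\Lotimes_\Lambda R_\sigma\to E'_\sigma\otimes_{\Lambda_\sigma}R_\sigma .
\]
The target is flat over $R_\sigma$. For $j\in\sigma$, the element $b_j\in I$ is a non-zero-divisor in $R_\sigma$, so the target has no torsion. Thus every $R_\sigma$ is transversal to $E$. By (3), $R\to R_\bullet$ is a weak isomorphism, and Lemma~\ref{lemma:descent} finishes the proof.
\end{proof}

It remains to pass from negligible cohomology to openness of the differentials. For $n\geq1$, let $I_n=(a_1^n,\dots,a_r^n)$ and $\Kos_n=\Kos(a_1^n,\dots,a_r^n)$. For $m\geq n$, the transition map $\Kos_m\to\Kos_n$ multiplies the basis vector $e_{j_1}\wedge\dots\wedge e_{j_p}$ by $(a_{j_1}\cdots a_{j_p})^{m-n}$.

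An inverse system $\{M_n\}$ is \emph{pro-zero} if for every $n$ the map $M_m\to M_n$ vanishes for some $m\geq n$. Such systems form a Serre subcategory. A \emph{pro-isomorphism} is a map of systems with pro-zero kernel and cokernel.

\begin{defn} An $R$-module $M$ is \emph{weakly proregular} if $\{\rH_p(\Kos_n\otimes M)\}_n$ is pro-zero for every $p>0$.
\end{defn}

Let $L_n$ be obtained from $\Kos_n$ by deleting the term $\bigwedge^0$ and shifting, so that $\bigwedge^1$ sits in degree $0$. The transition maps $L_m\to L_n$ have entries in $I^{m-n}$. The last Koszul differential gives maps $L_n\otimes M\to I_nM$, compatible with transitions. The cohomology modules of their cones are the $\rH_p(\Kos_n\otimes M)$ with $p>0$.

\begin{lemma}\label{lemma:pro} Let $N$ be a finite complex of $R$-modules.
\begin{enumerate}
\item If $N$ has negligible cohomology, then $\{\rH^i(L_n\otimes N)\}_n$ is pro-zero for all $i$.
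\item If the terms of $N$ are weakly proregular, then $\{\rH^i(L_n\otimes N)\}_n\to\{\rH^i(I_nN)\}_n$ is a pro-isomorphism for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $L_n$ is a finite complex of free modules. So the canonical filtration reduces (1) to the case of a single module $N$ with $I^cN=0$. Then $L_{n+c}\otimes N\to L_n\otimes N$ is zero. The filtration by degree reduces (2) to the case of a single module, where it is the definition.
\end{proof}

\begin{lemma}\label{lemma:wpr} If $(R,I)$ is flat-adhesive, then $R$ is weakly proregular.
\end{lemma}
\begin{proof}
Let $R_\bullet$ be the \v{C}ech complex of $\Bl_I\Spec R$ for the generators $a_1,\dots,a_r$. We first show that each $R_\sigma$ is weakly proregular. After renumbering, $a_1$ is a non-zero-divisor in $R_\sigma$ that divides every $a_j$. The map
\[
\Kos_n\otimes R_\sigma\to\Kos(a_2^n,\dots,a_r^n)\otimes R_\sigma/a_1^nR_\sigma
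\]
is then a quasi-isomorphism, compatible with transitions. On the right, the transition from $2n$ to $n$ vanishes in positive homological degrees, because $a_j^n\in a_1^nR_\sigma$. \smallskip

By Theorem~\ref{thm:blow-up} and Lemma~\ref{lemma:pro}, both maps in
\[
L_n\to L_n\otimes R_\bullet\to I_nR_\bullet
\]
induce pro-isomorphisms on cohomology. The last complex lives in non-negative degrees. So $\rH_p(\Kos_n)=\rH^{1-p}(L_n)$ is pro-zero for $p\geq2$. Finally, $\rH_1(\Kos_n)=\ker(\rH^0(L_n)\to R)$ lies in the kernel of $\rH^0(L_n)\to\rH^0(I_nR_\bullet)$, which is pro-zero.
\end{proof}

\begin{thm}\label{thm:strict} Let $(R,I)$ be flat-adhesive, let $Y$ be as in Theorem~\ref{thm:blow-up}(2), and let $K=(R\to R_\bullet)$ be its augmented \v{C}ech complex. Then for every $k$ there is an $m$ such that each cocycle in $I^mK$ is the coboundary of an element of $I^kK$.
\end{thm}
\begin{proof}
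Outside $\rV(I)$, the morphism $\Spec R_\sigma\to\Spec R$ is an open immersion. So $R_\sigma$ is rigid-flat over $R$. By Lemmas~\ref{lemma:permanence} and~\ref{lemma:wpr}, all terms of $K$ are weakly proregular. By Theorem~\ref{thm:blow-up}, $K$ has negligible cohomology. The two parts of Lemma~\ref{lemma:pro} now show that $\{\rH^i(I_nK)\}_n$ is pro-zero for all $i$. This is the assertion, since the ideals $I_n$ and $I^n$ define the same topology.
\end{proof}

\end{document}
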